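\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\M}{\mathcal M}
\newcommand{\Co}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Sharp quantitative stability of Liouville's theorem]{On the sharp quantitative stability of Liouville's theorem for maps of arbitrary degree in dimension $n\geq3$}
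\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq3$, let $u\in W^{1,n}(\Sn;\Sn)$ have degree $d\geq1$, and let $\delta(u)$ be the excess of its $n$-energy over the topological lower bound. Guerra, Lamy and Zemas \cite{GLZ} proved the sharp stability estimate for $d=1$, and Rupflin \cite{Rup} treated all degrees in dimension two. We settle the case $n\geq3$, $d\geq2$, where no minimizer exists and bubbling is unavoidable. There are M\"obius maps $\phi_1,\dots,\phi_d$, with interaction parameters $q_{ij}$, such that
\[
\Big\|\nabla u-\sum_{i=1}^d\nabla\phi_i\Big\|_{L^n}^n+\sum_{i\ne j}q_{ij}^{n/2}\leq C(n,d)\,\delta(u).
\]
Both exponents are optimal. This follows from a stronger statement: $\delta(u)$ is comparable, from above and below, to a distance measured on the dominance regions of the bubbles. The constant in that comparison must depend on $d$. We also prove the interior Friesecke--James--M\"uller estimate for the whole cone of conformal matrices, removing the compactness hypothesis of Faraco and Zhong \cite{FaZ}. It holds in $L^p$ for all $p\geq n$, and in even dimensions exactly for $p>n/2$.
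\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and main results}
Let $n\geq3$. We study approximate solutions of the Cauchy--Riemann system
\[
\nabla u\in\Co:=\{\lambda R:\ \lambda\geq0,\ R\in SO(n)\}.
\]
For a matrix with $n$ columns put $|A|^2:=\frac1n\operatorname{tr}A^TA$, so that $|I|=1$. The residual of $u$ is $e_u:=e(\nabla u)$, where $e(A):=\dist(A,\Co)\leq|A|$. One has $\det A\leq|A|^n$, with equality exactly on $\Co$. Moreover $|I+H|^n-\det(I+H)=n|H|^2+O(|H|^3)$ for symmetric trace-free $H$. By homogeneity,
\begin{equation}\label{eq:F}
|A|^n-\det A\asymp|A|^{n-2}e(A)^2 .
\end{equation}

For $u\in W^{1,n}(\Sn;\Sn)$ we compute $e_u$ and the Jacobian $J_u$ in oriented orthonormal frames, and we compare gradients of different maps as matrices with $n+1$ rows. Put $\omega:=|\Sn|$ and, for $1<s\leq n$,
\[
\delta(u):=\int|\nabla u|^n-\omega\deg u=\int\big(|\nabla u|^n-J_u\big),\qquad
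\Gamma_s(u):=\int|\nabla u|^{n-s}e_u^s .
\]
Then $\Gamma_n\leq\Gamma_s$, and $\delta\asymp\Gamma_2$ by \eqref{eq:F}. These integrals are conformally invariant. We therefore identify the domain with $\R^n\cup\{\infty\}$ through the orientation-preserving inverse stereographic projection $\sigma$. Every element of the group $\M$ of orientation-preserving M\"obius maps of $\Sn$ is then a bubble:
\begin{equation}\label{eq:bubble}
\phi(x)=O\,\sigma(\lambda(x-z)),\qquad|\nabla\phi(x)|=\frac{2\lambda}{1+\lambda^2|x-z|^2},\qquad O\in SO(n+1),\ \lambda>0,\ z\in\R^n .
\end{equation}
Liouville's theorem says that $\delta(u)=0$ only for constants and bubbles. In degree one it has the following quantitative form.

\begin{theorem}[Guerra, Lamy and Zemas \cite{GLZ}]\label{thm:GLZ}
Let $n\geq3$. If $u\in W^{1,n}(\Sn;\Sn)$ has degree one, then $\inf_{\phi\in\M}\int|\nabla u-\nabla\phi|^n\leq C(n)\delta(u)$.
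\end{theorem}

For $n=2$ the degree-one estimate is due to Bernand-Mantel, Muratov and Simon \cite{BMS}, with other proofs in \cite{Top,HZ}. Deng, Sun and Wei \cite{DSW2} showed that it fails in degree two. Rupflin \cite{Rup} then proved the sharp estimate for all degrees, which involves a collection of rational maps and the rate $\delta(1+|\log\delta|)$.

For $n\geq3$ and $d\geq2$ the infimum of $\delta$ is zero but is not attained, and minimizing sequences split into $d$ bubbles. The stability problem is then a quantitative bubble decomposition. Such problems were solved for the Yamabe equation in \cite{CFM,FG,DSW} and for the Hartree equation by Dai, Hu and Peng \cite{DHP}. To our knowledge this one has remained open. We measure the distance to a family of bubbles as follows.

\begin{defn}[Dominance regions and interaction]
Let $\Phi=(\phi_1,\dots,\phi_d)\in\M^d$, with parameters $(z_i,\lambda_i)$. The \emph{dominance region} $\Omega_i$ is the set where $|\nabla\phi_i|=\max_j|\nabla\phi_j|$, ties going to the smallest index. Put
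\begin{gather*}
G(u,\phi):=\big(|\nabla u|+|\nabla\phi|\big)^{n-s}\big(|\nabla u-\nabla\phi|+|\nabla\phi|\,|u-\phi|\big)^s,\\
\D_s(u,\Phi):=\sum_{i=1}^d\Big(\int_{\Omega_i}G(u,\phi_i)+\int_{\Omega_i^c}|\nabla\phi_i|^n\Big),\qquad
q_{ij}:=\Big(\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}+\lambda_i\lambda_j|z_i-z_j|^2\Big)^{-1}.
\end{gather*}
\end{defn}

\begin{theorem}\label{thm:main}
Let $n\geq3$, $d\geq1$ and $1<s\leq n$. There is $C=C(n,d,s)$ such that for every $u\in W^{1,n}(\Sn;\Sn)$ of degree $d$ there is $\Phi\in\M^d$ with
\begin{equation}\label{eq:main}
\Gamma_s(u)\leq\D_s(u,\Phi)\leq C\,\Gamma_s(u).
\end{equation}
The first inequality holds for every $\Phi\in\M^d$. Moreover, the family in \eqref{eq:main} satisfies
\begin{equation}\label{eq:sum}
\Big\|\nabla u-\sum_{i=1}^d\nabla\phi_i\Big\|_{L^n}^n+\sum_{i\neq j}q_{ij}^{n/2}\leq C\,\Gamma_s(u).
\end{equation}
\end{theorem}

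\begin{rmk}
No smallness is assumed, and negative degrees are handled by a reflection. The case $d=1$, $s=2$ contains Theorem \ref{thm:GLZ}, which we do not use. The case $s=n$ is stronger than Theorem \ref{thm:GLZ} already for $d=1$, since $\Gamma_n(u)$ can be of order $\delta(u)^{n/2}$.
\end{rmk}

The proof also gives a local result. For $X\subset\R^n$, let $\M(X)$ consist of the constant maps and of the orientation-preserving M\"obius transformations $\psi$ of $\R^n\cup\{\infty\}$ whose pole $\psi^{-1}(\infty)$ is not in $X$.

\begin{theorem}\label{thm:local}
Let $n\geq3$. Assume that $p\geq n$, or that $n$ is even and $p>n/2$. Let $1<s\leq p$, let $U\subset\R^n$ be open and connected, and let $K\subset U$ be compact. There is $C=C(n,p,s,K,U)$ such that for every $v\in W^{1,p}_{\loc}(U;\R^n)$ some $\psi\in\M(K)$ satisfies
\begin{equation}\label{eq:locals}
\int_K\big(|\nabla v|+|\nabla\psi|\big)^{p-s}|\nabla v-\nabla\psi|^s\leq C\int_U|\nabla v|^{p-s}e_v^s .
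\end{equation}
In particular, for $s=p$,
\begin{equation}\label{eq:local}
\int_K|\nabla v-\nabla\psi|^p\leq C\int_U\dist(\nabla v,\Co)^p .
\end{equation}
\end{theorem}

\begin{rmk}
We do not treat odd $n$ with $n/2<p<n$. An estimate in all of that range would contain the Liouville theorem conjectured by Iwaniec and Martin \cite{IM1,IM2} for those exponents. Our proof applies to every $p$ for which the qualitative compactness of Definition \ref{def:adm} holds. The constants come from compactness arguments and are not explicit.
\end{rmk}

\begin{theorem}\label{thm:sharp}
Let $n\geq3$ and $1<s\leq n$.
\begin{enumerate}
\item[(i)] For each $d\geq1$ there are maps $u_\eps$ of degree $d$ such that, as $\eps\to0$,
\[
\delta(u_\eps)\asymp\Gamma_s(u_\eps)\asymp\eps^n,\qquad
\inf_{\Phi\in\M^d}\Big\|\nabla u_\eps-\sum_i\nabla\phi_i\Big\|_{L^n}^n\geq c\,\eps^n .
\]
If $d\geq2$, any families $\Phi_\eps$ with $\D_s(u_\eps,\Phi_\eps)\to0$ satisfy $\liminf_{\eps\to0}\eps^{-n}\max_{i\neq j}q_{ij}^{n/2}>0$.
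\item[(ii)] The best constant in \eqref{eq:main} tends to infinity as $d\to\infty$.
\item[(iii)] Estimate \eqref{eq:local} fails for $1<p\leq n/2$. For $p>n/2$ it fails if both $K$ and $U$ are replaced by the open unit ball.
\end{enumerate}
\end{theorem}

Taking $s=2$ in Theorem \ref{thm:main} determines the deficit up to constants.

\begin{corollary}
For maps of degree $d\geq1$ one has $\delta(u)\asymp\inf_{\Phi\in\M^d}\D_2(u,\Phi)$, with constants depending only on $n$ and $d$. In particular, \eqref{eq:sum} holds with $C(n,d)\delta(u)$ on the right.
\end{corollary}

For related stability results we refer to \cite{CKW,FZ,JXZ,LiuZ,LZ}.

\subsection{Sketch of the proof}
We write $A\asymp B$ when the ratio is bounded above and below by positive constants, and $B_r:=B(0,r)$.

\paragraph{\textbf{The interaction.}}
Let $d\geq2$ and let $\Gamma_n(u)$ be small. Among the annuli that separate the bubbles of $u$, take one of almost least energy. If this energy were much larger than $\Gamma_n(u)$, magnifying the target would produce a nonconstant M\"obius transformation in the limit. Such a map has only one pole, while the annulus has bubbles on both sides. Near a concentration point that is not the pole we would find a separating annulus of much smaller energy. So the least energy is $O(\Gamma_n(u))$.

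\paragraph{\textbf{Induction on the degree.}}
Cutting along this annulus gives two maps of smaller positive degree whose residuals are $O(\Gamma_s(u))$. Their bubbles form the family $\Phi$.

\paragraph{\textbf{One bubble.}}
Near the identity we use the conformal Korn inequality where the perturbation is small, and a covering argument where it is large.

\paragraph{\textbf{Sharpness.}}
The examples are piecewise M\"obius maps made from inversions in disjoint balls.

\subsection{Main difficulties and new ingredients}\leavevmode

\paragraph{\textbf{The singular vertex of the cone.}}
The system cannot be linearized where the bubbles are small. Dai, Hu and Peng \cite{DHP} meet the same obstacle for the strongly singular Hartree equation, and we take one device from them. They split space into dominance regions, and measure interactions by integrals over those regions. Like us, they expand the nonlinearity only where the perturbation is smaller than the background, and work with integral norms throughout. Here the dominance regions also enter the statement, which is what makes the two-sided bound \eqref{eq:main} possible.

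\paragraph{\textbf{The interaction estimate.}}
In \cite{DSW,DHP} the interaction is bounded by testing the equation against a dilation mode. We use the least-energy annulus instead. This requires compactness after magnification, where no energy bound is available. Lemma \ref{lem:prop} supplies the bound by a weighted choice of a point.

\paragraph{\textbf{Large gradients.}}
The set where the perturbation is large cannot be absorbed in Korn's inequality directly. Lemma \ref{lem:CZ} controls it using qualitative compactness alone, in the manner of Caffarelli and Peral \cite{CP}. The lemma loses a boundary layer, but the widths of these layers are summable along our iteration.

\paragraph{\textbf{Comparison with previous work.}}
Estimate \eqref{eq:local} is the conformal analogue of the theorem of Friesecke, James and M\"uller \cite{FJM}, whose use of Korn's inequality we follow. Reshetnyak \cite{Res2} proved such estimates for maps of uniformly small distortion. Faraco and Zhong \cite{FaZ} proved an $L^2$ estimate with $\Co$ replaced by a compact, rotation-invariant subset of $\Co\setminus\{0\}$. For the whole cone, qualitative stability is due to Reshetnyak for $p=n$, to Yan and Zhou \cite{YZ} for $p$ near $n$, and to M\"uller, \v Sver\'ak and Yan \cite{MSY} for $p\geq n/2$ in even dimensions. Lemma \ref{lem:adm} belongs to this circle of results, and we include its proof. Lemma \ref{lem:cc} is the usual bubbling analysis \cite{BC,Lions}. Splitting a map along necks is also central in \cite{Rup}. The examples in Section \ref{sec:sharp} are finite versions of a construction of Iwaniec and Martin \cite{IM1,IM2}.

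\subsection{Organization of the paper}
Section \ref{sec:conf} describes configurations of bubbles. Section \ref{sec:main} deduces Theorem \ref{thm:main} from the interaction estimate of Section \ref{sec:int} and the error estimate of Section \ref{sec:err}. Section \ref{sec:err} also proves Theorem \ref{thm:local}, and Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}. Appendix \ref{sec:app} collects the Euclidean tools and does not depend on the other sections.

\section{Configuration of Bubbles}\label{sec:conf}

Smooth maps are dense in $W^{1,n}(\Sn;\Sn)$ \cite{SU}. Hence the degree is an integer and
\begin{equation}\label{eq:deg}
\int\chi(u)J_u=\deg u\int_{\Sn}\chi\qquad\text{for all }\chi\in C(\Sn).
\end{equation}
For $\deg u=d\geq0$, formula \eqref{eq:F} and the inequalities of H\"older and Young give
\begin{equation}\label{eq:energy}
\delta(u)\leq C\Big(\int|\nabla u|^n\Big)^{1-2/n}\Gamma_n(u)^{2/n},\qquad\int|\nabla u|^n\leq C\big(d+\Gamma_n(u)\big).
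\end{equation}
So in a fixed degree, $\Gamma_n(u_k)\to0$ implies $\delta(u_k)\to0$. We also note that
\begin{equation}\label{eq:G}
|\nabla u-\nabla\phi|^n\leq G(u,\phi)\leq C\big(|\nabla u|^n+|\nabla\phi|^n\big).
\end{equation}
Consequently
\begin{equation}\label{eq:trivial}
\D_s(u,\Phi)\leq C\big(d+\Gamma_n(u)\big)\qquad\text{for every }\Phi\in\M^d .
\end{equation}

\begin{lemma}\label{lem:dom}
Let $\Phi\in\M^d$ and define $H(u,\Phi):=\min_i\{G(u,\phi_i)+\sum_{j\neq i}|\nabla\phi_j|^n\}$ pointwise. Then
\begin{equation}\label{eq:H}
\sum_j|\nabla\phi_j|^n\leq C\big(|\nabla u|^n+H(u,\Phi)\big),\qquad\Gamma_s(u)\leq\D_s(u,\Phi)\leq C\int H(u,\Phi).
\end{equation}
Moreover, the left-hand side of \eqref{eq:sum} is at most $C(n,d)\D_s(u,\Phi)$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:G}. Let $x\in\Omega_i$. If the minimum defining $H$ is attained at an index $l\neq i$, then $H\geq|\nabla\phi_i|^n\geq|\nabla\phi_l|^n$. Hence $\sum_j|\nabla\phi_j|^n\leq2H$, and $|\nabla u|^n\leq CH$ by \eqref{eq:G}. So in all cases $G(u,\phi_i)+\sum_{j\neq i}|\nabla\phi_j|^n\leq CH$ on $\Omega_i$, which gives the last inequality in \eqref{eq:H}.

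Next choose $O\in SO(n+1)$ with $O\phi_i(x)=u(x)$ and $\|O-I\|_{\rm op}\leq|u(x)-\phi_i(x)|$. The matrix $O\nabla\phi_i(x)$ is an orientation-preserving conformal map into $T_{u(x)}\Sn$. Thus $e_u\leq|\nabla u-\nabla\phi_i|+|\nabla\phi_i||u-\phi_i|$, and $\Gamma_s\leq\D_s$.

The bound for the first term of \eqref{eq:sum} follows from the triangle inequality on each $\Omega_i$. For the second, let $\lambda_i\geq\lambda_j$ and $R:=q_{ij}^{-1/2}$. On $B(z_i,R/\lambda_i)$ we have
\[
1+\lambda_i^2|x-z_i|^2\leq2R^2,\qquad1+\lambda_j^2|x-z_j|^2\leq4R^2\lambda_j/\lambda_i .
\]
So both gradients have norm at least $\lambda_i/(2R^2)$ there. At each point one of the two bubbles is not dominant, and therefore
\[
\D_s(u,\Phi)\geq\int\min\{|\nabla\phi_i|,|\nabla\phi_j|\}^n\geq2^{-n}|B_1|\,q_{ij}^{n/2}.\qedhere
\]
\end{proof}

We write $A(z,r):=B(z,2r)\setminus B(z,r)$.

\begin{lemma}[Cutting]\label{lem:cut}
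There is $\eps_1=\eps_1(n)>0$ with the following property. Let $u\in W^{1,n}(\Sn;\Sn)$ and $a:=\int_{A(z,r)}|\nabla u|^n\leq\eps_1$. Then there are a ball $B=B(z,t)$ with $r<t<2r$ and maps $u^\pm\in W^{1,n}(\Sn;\Sn)$ such that $u^-=u$ in $B$, $u^+=u$ in $B^c$, and
\begin{gather}
\int_{B^c}|\nabla u^-|^n+\int_B|\nabla u^+|^n\leq Ca,\qquad\deg u^-+\deg u^+=\deg u,\label{eq:cut1}\\
\Big|\omega\deg u^--\int_B|\nabla u|^n\Big|+\Big|\omega\deg u^+-\int_{B^c}|\nabla u|^n\Big|\leq Ca+\delta(u).\label{eq:cut2}
\end{gather}
\end{lemma}

\begin{proof}
Assume $z=0$ and $r=1$. Choose $t\in(1,2)$ such that the trace of $u$ lies in $W^{1,n}(\partial B_t)$ and $\int_{\partial B_t}|\nabla u|^n\leq a$. Since $\partial B_t$ has dimension $n-1$, Morrey's inequality gives $y\in\Sn$ with $|u-y|\leq Ca^{1/n}\leq1/2$ on $\partial B_t$. For $x\in B_t$, let $h(x)$ be the radial projection onto $\Sn$ of
\[
y+\frac{|x|}t\Big(u\Big(\frac{tx}{|x|}\Big)-y\Big).
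\]
Then $h=u$ on $\partial B_t$ and $\int_{B_t}|\nabla h|^n\leq Ca$. Put $u^+:=h$ in $B_t$ and $u^-(x):=h(t^2x/|x|^2)$ outside $B_t$. The two fillings have equal energies and opposite Jacobian integrals. This gives \eqref{eq:cut1} and \eqref{eq:cut2}.
\end{proof}

For $y\in\Sn$, let $\pi_y$ be an orientation-preserving stereographic projection from $-y$ that maps the hemisphere $\{\xi\cdot y\geq0\}$ onto $\overline{B_1}$. Given an $\Sn$-valued map $u$, reflect its values across the equator wherever $u\cdot y<0$, and then apply $\pi_y$. We call the resulting $\R^n$-valued map $u^y$. Almost everywhere,
\begin{equation}\label{eq:fold}
\tfrac12|\nabla u|\leq|\nabla u^y|\leq|\nabla u|,\qquad\text{and}\qquad u=\pi_y^{-1}\circ u^y,\qu\ e_{u^y}\leq e_u\ \text{ on }\{u\cdot y\geq0\}.
\end{equation}

\begin{lemma}[Folding]\label{lem:fold}
There is $\eps_0=\eps_0(n)>0$ such that, if $u\in W^{1,n}(B_2;\Sn)$, $y\in\Sn$ and $\|u-y\|_{W^{1,n}(B_2)}\leq\eps_0$, then
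\[
\int_{B_1\cap\{u\cdot y<0\}}\big(1+|\nabla u|^n\big)\leq C\int_{B_2}e_u^n,\qquad
\int_{B_1}|\nabla u^y|^{n-s}e_{u^y}^s\leq C\int_{B_2}|\nabla u|^{n-s}e_u^s .
\]
\end{lemma}

\begin{proof}
By Fubini's theorem and Morrey's inequality, $u\cdot y>1/2$ on $\partial B_t$ for some $t\in(1,2)$. Let $V:=\{\xi\in\Sn:\xi\cdot y<1/2\}$. Take a smooth $\Theta:\Sn\to\Sn$ that equals $y$ outside $V$ and is an orientation-preserving diffeomorphism of $V$ onto $\Sn\setminus\{y\}$. Extend $\Theta\circ u$ by $y$ outside $B_t$. This map has energy at most $C\eps_0^n<\omega$, so its degree is zero.

Every $f\in C_c(V)$ has the form $\chi(\Theta)J_\Theta$ with $\chi$ continuous. So \eqref{eq:deg} gives $\int_{B_t}f(u)J_u=0$. By dominated convergence, $\int_WJ_u=0$ for $W:=B_t\cap u^{-1}(V)$. Now \eqref{eq:F} gives $\int_W|\nabla u|^n\leq C\int_W|\nabla u|^{n-2}e_u^2$, and H\"older's inequality yields
\[
\int_W|\nabla u|^n\leq C\int_We_u^n .
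\]
Poincar\'e's inequality for $(\frac12-u\cdot y)_+\in W^{1,n}_0(B_t)$ bounds $|B_t\cap\{u\cdot y<0\}|$ by the same quantity. This proves the first estimate. The second follows from it and \eqref{eq:fold}.
\end{proof}

\begin{lemma}[Concentration]\label{lem:cc}
Let $u_k$ have degree $d\geq1$ and $\Gamma_n(u_k)\to0$. Along a subsequence there are a map $u$, constant or in $\M$, a finite set $\Sigma\subset\Sn$, and integers $m_z\geq1$ such that
\[
u_k\to u\ \text{ in }W^{1,n}_{\loc}(\Sn\setminus\Sigma),\qquad|\nabla u_k|^n\overset*\rightharpoonup|\nabla u|^n+\omega\sum_{z\in\Sigma}m_z\delta_z .
\]
After composing each $u_k$ with a suitable translation and dilation, we may assume that $u\in\M$ and $\Sigma\subset\{\infty\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, along a subsequence $u_k\rightharpoonup u$ and $|\nabla u_k|^n\overset*\rightharpoonup\mu$, with $\mu(\Sn)=d\omega$. Let $\Sigma$ be the set of atoms of $\mu$ of mass at least $\eps_*$, a small dimensional constant.

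Near a point outside $\Sigma$, choose coordinates in which $\mu(\overline{B_2})<\eps_*$. By Poincar\'e's inequality, Lemma \ref{lem:fold} applies along a subsequence with a fixed $y$. The maps $u_k^y$ are bounded in $W^{1,n}(B_1)$, and their residuals tend to zero in $L^n(B_1)$. By Lemma \ref{lem:adm} they subconverge in $W^{1,n}_{\loc}(B_1)$ to an element $\psi$ of $\M(B_1)$. Lemma \ref{lem:fold} and \eqref{eq:fold} then give $u_k\to\pi_y^{-1}\circ\psi$ in $W^{1,n}_{\loc}(B_1)$. Hence $u_k\to u$ strongly off $\Sigma$. Since $\Sn\setminus\Sigma$ is connected, analytic continuation shows that $u$ is constant or in $\M$.

For $z\in\Sigma$, choose coordinates with $z\neq\infty$ and apply Lemma \ref{lem:cut} to $u_k$ on $A(z,r)$. Letting $k\to\infty$ and then $r\to0$ in \eqref{eq:cut2} gives $\mu(\{z\})\in\omega\mathbb Z$.

Finally, translate and dilate so that $\sup_x\int_{B(x,1)}|\nabla u_k|^n=\int_{B_1}|\nabla u_k|^n=\omega/2$. Then $\mu$ has no atom in $\R^n$, and $u$ has energy $\omega/2$ in $B_1$.
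\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

An annulus $A(z,r)$ is \emph{separating} for $u$ if
\[
\int_{B(z,r)}|\nabla u|^n\geq\frac\omega2\qquad\text{and}\qquad\int_{B(z,2r)^c}|\nabla u|^n\geq\frac\omega2 .
\]
Let $m(u)$ be the infimum of $\int_A|\nabla u|^n$ over all separating annuli $A$. The next two propositions are proved in Sections \ref{sec:int} and \ref{sec:err}.

\begin{proposition}\label{prop:neck}
For $d\geq2$ there are $\eta,C>0$, depending only on $n$ and $d$, such that $m(u)\leq C\,\Gamma_n(u)$ whenever $\deg u=d$ and $\Gamma_n(u)\leq\eta$.
\end{proposition}

\begin{proposition}\label{prop:one}
If $\deg u=1$, there is $\phi\in\M$ with $\int G(u,\phi)\leq C(n,s)\Gamma_s(u)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:dom}, it suffices to find $\Phi$ with $\int H(u,\Phi)\leq C\Gamma_s(u)$. We use induction on $d$. The case $d=1$ is Proposition \ref{prop:one}.

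Let $d\geq2$. Lemma \ref{lem:cc}, applied to a constant sequence, shows that $\Gamma_n(u)>0$. If $\Gamma_n(u)$ exceeds a fixed positive constant, every $\Phi$ works by \eqref{eq:trivial}. So we may assume that $\Gamma_n(u)$, and hence $\delta(u)$, is as small as we wish.

Proposition \ref{prop:neck} gives a separating annulus of energy $a\leq C\Gamma_n(u)$. Let $B$ and $u^\pm$ be given by Lemma \ref{lem:cut}. By \eqref{eq:cut2}, both degrees are at least $\frac12-(Ca+\delta(u))/\omega>0$. Their sum is $d$, so both lie in $\{1,\dots,d-1\}$. By \eqref{eq:cut1},
\[
\Gamma_s(u^-)+\Gamma_s(u^+)\leq\Gamma_s(u)+Ca\leq C\,\Gamma_s(u).
\]
The induction hypothesis gives families $\Phi^\pm$ with $\int H(u^\pm,\Phi^\pm)\leq C\Gamma_s(u)$. Let $\Phi\in\M^d$ be their concatenation. In $B$ we have $u=u^-$, so \eqref{eq:H} gives
\[
H(u,\Phi)\leq H(u^-,\Phi^-)+\sum_j|\nabla\phi_j^+|^n\leq H(u^-,\Phi^-)+C\big(|\nabla u^+|^n+H(u^+,\Phi^+)\big).
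\]
The same inequality holds in $B^c$ with the signs exchanged. Integrating and using \eqref{eq:cut1} completes the induction.
\end{proof}

\section{Estimates for the Interaction}\label{sec:int}

In the first two lemmas, $p$ is admissible in the sense of Definition \ref{def:adm}.

\begin{lemma}\label{lem:prop}
Let $U\subset\R^n$ be bounded, open and connected, and put $\rho(x):=\frac18\dist(x,\partial U)$. Let $x_0\in U$ and let $K\subset U$ be compact. There is $C$ such that, for all $v\in W^{1,p}(U;\R^n)$,
\[
\int_K|\nabla v|^p\leq C\Big(\int_{B(x_0,\rho(x_0))}|\nabla v|^p+\int_Ue_v^p\Big).
\]
\end{lemma}

\begin{proof}
Put $f(x):=\int_{B(x,\rho(x))}|\nabla v|^p$. Call $x,y\in U$ neighbours if $|x-y|\leq\min\{\rho(x),\rho(y)\}$. In that case $\rho(y)\geq\frac78\rho(x)$ and $B(y,\rho(y))\subset B(x,3\rho(x))$. Let $\ell(x)$ be the least number of steps between neighbours needed to join $x_0$ to $x$. This function is bounded on compact subsets of $U$. Set
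\[
c_0:=\tfrac12\big(\tfrac78\big)^n9^{-p},\qquad L:=4/c_0,\qquad M:=\sup_{U}L^{-\ell}f<\infty .
\]
We may assume $M>0$. Choose $x$ with $L^{-\ell(x)}f(x)\geq M/2$.

On $B(x,6\rho(x))$ we have $\rho\geq\rho(x)/4$. Hence $\ell\leq\ell(x)+24$ and $f\leq2L^{24}f(x)$ there. Covering this ball by balls of radius $\rho(x)/4$, we get
\begin{equation}\label{eq:doubling}
\int_{B(x,6\rho(x))}|\nabla v|^p\leq C(n)L^{24}f(x).
\end{equation}

We claim that there is $\eta=\eta(n,p)>0$ with the following property: if \eqref{eq:doubling} holds and $\int_Ue_v^p\leq\eta f(x)$, then $f(y)\geq c_0f(x)$ for all neighbours $y$ of $x$. Suppose not, and normalize a sequence of counterexamples so that $x=0$, $\rho(x)=1$, $f(x)=1$, and the maps have mean zero on $B_1$. By admissibility a subsequence converges in $W^{1,p}(B_3)$ to some $\psi\in\M(B_6)$ with $\int_{B_1}|\nabla\psi|^p=1$. By \eqref{eq:harnack}, $\int_B|\nabla\psi|^p\geq2c_0$ for every ball $B\subset B_3$ of radius at least $7/8$. This contradiction proves the claim.

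Suppose now that $x\neq x_0$ and $\int_Ue_v^p\leq\eta f(x)$. Take a neighbour $y$ with $\ell(y)=\ell(x)-1$. Then $L^{-\ell(y)}f(y)\geq4L^{-\ell(x)}f(x)\geq2M$, which is impossible. Therefore
\[
M\leq2f(x)\leq2\max\Big\{f(x_0),\ \eta^{-1}\int_Ue_v^p\Big\}.
\]
The lemma follows by covering $K$ with finitely many balls $B(y,\rho(y))$.
\end{proof}

\begin{lemma}\label{lem:blow}
Let $U\subsetneq\R^n$ be open and connected, let $K\subset U$ be compact, and let $v_k\in W^{1,p}_{\loc}(U;\R^n)$. Assume that $\int_K|\nabla v_k|^p>0$ and that
\[
\int_{K'}e_{v_k}^p=o\Big(\int_K|\nabla v_k|^p\Big)\qquad\text{for every compact }K'\subset U .
\]
Then there are $a_k>0$ and $b_k\in\R^n$ such that a subsequence of $(v_k-b_k)/a_k$ converges in $W^{1,p}_{\loc}(U)$ to a nonconstant $\psi\in\M(U)$.
\end{lemma}

\begin{proof}
Fix $x_0\in U$, and let $K_0$ be the union of $K$ and the closed ball $\overline{B}(x_0,\frac18\dist(x_0,\partial U))$. Put $a_k^p:=\int_{K_0}|\nabla v_k|^p$, and let $b_k$ be the mean of $v_k$ over this ball. Apply Lemma \ref{lem:prop} on an exhaustion of $U$ by connected open sets $U'\Subset U$. Together with Poincar\'e's inequality, it shows that $(v_k-b_k)/a_k$ is bounded in $W^{1,p}_{\loc}(U)$. The residuals tend to zero in $L^p_{\loc}(U)$, so admissibility gives the limit $\psi$. It satisfies $\int_{K_0}|\nabla\psi|^p=1$.
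\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:neck}]
Suppose that there are maps $u_k$ of degree $d$ with $\Gamma_n(u_k)\to0$ and $m_k:=m(u_k)>k\,\Gamma_n(u_k)$. The quantities $m$ and $\Gamma_n$ are invariant under translations and dilations. We pass to subsequences freely.

\emph{Step 1: $m_k\to0$.} By Lemma \ref{lem:cc} we may assume that $u_k\to\phi\in\M$ in $W^{1,n}_{\loc}(\R^n)$. The total energy tends to $d\omega\geq2\omega$. Hence, for each large $r$, the annulus $A(0,r)$ is separating for all large $k$. Its energy tends to $\int_{A(0,r)}|\nabla\phi|^n$, which tends to zero as $r\to\infty$.

\emph{Step 2: rescaling at the neck.} Choose a separating annulus of energy at most $2m_k$. After a new translation and dilation it is $A:=A(0,1)$. Apply the first part of Lemma \ref{lem:cc}. The limit map has no energy in $A$, so it is a constant $y$. Since $A$ is separating, $\Sigma$ meets both $\overline{B_1}$ and $\{|x|\geq2\}\cup\{\infty\}$. Thus $\Sigma$ has at least two points.

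For $z\in\Sigma$ put $A_r(z):=A(z,r)$ if $z\neq\infty$, and put $A_r(\infty):=A(0,1/r)$. For small $r$ the closure of $A_r(z)$ avoids $\Sigma$. Every atom has mass at least $\omega$, so $A_r(z)$ is separating for all large $k$. Consequently
\begin{equation}\label{eq:minimal}
\int_{A_r(z)}|\nabla u_k|^n\geq m_k\qquad\text{for each fixed small $r$ and all large $k$.}
\end{equation}

\emph{Step 3: magnifying the target.} Let $U:=\R^n\setminus\Sigma$ and $v_k:=u_k^y$. We have $u_k\to y$ in $W^{1,n}_{\loc}(U)$. Applying Lemma \ref{lem:fold} with $s=n$ on finitely many balls, we obtain for every compact $K'\subset U$
\[
\int_{K'}e_{v_k}^n\leq C_{K'}\Gamma_n(u_k)=o(m_k).
\]
By \eqref{eq:fold} and \eqref{eq:minimal}, Lemma \ref{lem:blow} applies with $p=n$ and $K$ the closure of one annulus $A_r(z)$. So $(v_k-b_k)/a_k\to\psi$ in $W^{1,n}_{\loc}(U)$, where $\psi$ is a nonconstant M\"obius transformation. Integrating over a closed ball contained in $A\setminus\Sigma$ gives $m_k\geq c\,a_k^n$ for large $k$, with $c>0$ independent of $k$.

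Choose $z\in\Sigma$ different from the pole of $\psi$. If $z$ is finite, $\nabla\psi$ is bounded near $z$. If $z=\infty$, then $|\nabla\psi|=O(|x|^{-2})$ at infinity. In both cases $\int_{A_r(z)}|\nabla\psi|^n\to0$ as $r\to0$. But \eqref{eq:minimal} and \eqref{eq:fold} give, for every small $r$,
\[
c\leq\limsup_k\frac{m_k}{a_k^n}\leq2^n\int_{A_r(z)}|\nabla\psi|^n .
\]
This is a contradiction.
\end{proof}

\section{Estimates for the Error Function}\label{sec:err}

Let $p$ be admissible and $1<s\leq p$. Put
\[
N(t):=t^s+t^p,\qquad E(v;U):=\int_U|\nabla v|^{p-s}e_v^s\geq\int_Ue_v^p .
\]
We give the M\"obius group a right-invariant Riemannian metric. Near the identity, its distance is comparable to the $C^1(B_3)$ distance.

\begin{lemma}\label{lem:step}
There are $\tau,C_1>0$ with the following property. Let $\frac32\leq r\leq2$, $v\in W^{1,p}(B_r;\R^n)$ and $\Xi:=\int_{B_r}N(|\nabla v-I|)\leq\tau$. Put $r'':=r-C_1(\Xi^{1/n}+\Xi^{1/s})$. Then there is a M\"obius transformation $\psi$ such that $\dist(\psi,\id)\leq C_1\Xi^{1/s}$, $B_{r''}\subset\psi(B_r)$, and
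\[
\int_{B_{r''}}N\big(|\nabla(v\circ\psi^{-1})-I|\big)\leq\tfrac14\Xi+C_1E(v;B_r).
\]
\end{lemma}

\begin{proof}
Write $w:=v-\id$, $g:=|\nabla w|$ and $E:=E(v;B_r)$. Let $\eps\in(0,\frac12)$ be chosen later. Constants denoted by $C$ do not depend on $\eps$.

Apply Lemma \ref{lem:CZ} with $A=I$, $m=p$, $2K_0\lambda=\eps$, and $\gamma$ small in terms of $\eps$. Note that $N(g)\leq C_\eps g^p$ where $g>\eps$. With $r':=r-C_\eps\Xi^{1/n}$ and $Z:=B_{r'}\cap\{g>\eps\}$, we obtain
\begin{equation}\label{eq:Z}
\int_ZN(g)\leq\eps\,\Xi+C_\eps E .
\end{equation}
We take $\tau$ so small that $r'\geq1$.

Let $SH$ denote the symmetric trace-free part of a matrix $H$. The tangent space of $\Co$ at $I$ is $\ker S$, so $|SH|\leq e(I+H)+C|H|^2$. On $B_{r'}\setminus Z$ we have $|\nabla v|\geq\frac12$, and hence
\[
|S\nabla w|^s\leq C|\nabla v|^{p-s}e_v^s+C\eps g^s .
\]
On $Z$ we use $|S\nabla w|\leq g$ and \eqref{eq:Z}. By Korn's inequality \eqref{eq:korn}, there is a conformal Killing field $X$ with $X(0)=0$ such that
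\[
\int_{B_{r'}}|\nabla w-\nabla X|^s\leq C\int_{B_{r'}}|S\nabla w|^s\leq C\eps\,\Xi+C_\eps E .
\]
The middle integral is also at most $\Xi$. Since the fields $X$ form a finite-dimensional space, $\|X\|_{C^2(B_4)}\leq C\Xi^{1/s}$.

Let $\psi$ be the time-one flow of $X$. Then $\dist(\psi,\id)\leq C\Xi^{1/s}$ and $\|\psi-\id-X\|_{C^1(B_3)}\leq C\Xi^{2/s}$. For $h:=|\nabla v-\nabla\psi|$ we get
\[
\int_{B_{r'}}h^s\leq C\eps\,\Xi+C\Xi^2+C_\eps E .
\]
If $\tau$ is small in terms of $\eps$, then $h\leq1$ on $B_{r'}\setminus Z$ and $h\leq2g$ on $Z$. By \eqref{eq:Z}, the same bound therefore holds for $\int_{B_{r'}}N(h)$.

Finally, $\psi(B_{r'})\supset B_{r''}$ for large $C_1$, and $\nabla(v\circ\psi^{-1})-I=\big((\nabla v-\nabla\psi)(\nabla\psi)^{-1}\big)\circ\psi^{-1}$. We change variables, and choose first $\eps$ and then $\tau$ small.
\end{proof}

\begin{proposition}\label{prop:pert}
If $v_k\to\id$ in $W^{1,p}(B_2;\R^n)$, there are M\"obius transformations $\Psi_k\to\id$ such that, for large $k$,
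\[
\int_{B_1}\Big(N(|\nabla v_k-\nabla\Psi_k|)+|v_k-\Psi_k|^s\Big)\leq C\,E(v_k;B_2).
\]
\end{proposition}

\begin{proof}
Fix a large $k$. Put $w_0:=v_k$, $r_0:=2$, $T_0:=\id$ and $E:=E(v_k;B_2)$. Given $w_j=v_k\circ T_j^{-1}$ on $B_{r_j}$, let
\[
\Xi_j:=\int_{B_{r_j}}N(|\nabla w_j-I|).
\]
If $\Xi_j\leq8C_1E$, stop. Otherwise apply Lemma \ref{lem:step} to $w_j$ to obtain $\psi_j$ and $r_{j+1}$, and put $T_{j+1}:=\psi_j\circ T_j$.

Suppose that $\Xi_i\leq2^{-i}\Xi_0$ for all $i\leq j$. Since $\Xi_0$ is small, summing geometric series gives $r_j\geq\frac32$ and $\dist(T_j,\id)\leq C\Xi_0^{1/s}$. We have $e(AB)=|B|e(A)$ for $B\in\Co$, so a change of variables gives $E(w_j;B_{r_j})\leq2E$. If we have not stopped, then $\Xi_{j+1}\leq\frac14\Xi_j+2C_1E\leq\frac12\Xi_j$. Thus the procedure is well defined.

At every stage $T_j(B_1)\subset B_{3/2}$, so $\int_{B_1}N(|\nabla v_k-\nabla T_j|)\leq C\Xi_j$. Let $T$ be the last $T_j$ if the procedure stops, and the limit of the $T_j$ if it does not. In both cases
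\[
\int_{B_1}N(|\nabla v_k-\nabla T|)\leq CE,\qquad\dist(T,\id)\leq C\Xi_0^{1/s}.
\]
Put $\Psi_k:=T+\fint_{B_1}(v_k-T)$ and apply Poincar\'e's inequality in $L^s$. Since $\Xi_0\to0$ as $k\to\infty$, we have $\Psi_k\to\id$.
\end{proof}

To pass from balls to larger sets we use the following fact. Let $V$ be a bounded nonempty open set and let $K$ be compact. For $\Psi,\Psi'$ near the identity,
\begin{equation}\label{eq:patch}
\|\Psi-\Psi'\|_{C^1(K)}\leq C\dist(\Psi,\Psi')\leq C\|\Psi-\Psi'\|_{L^s(V)} .
\end{equation}
Indeed, no nonzero conformal Killing field vanishes on $V$, so $\Psi\mapsto\Psi|_V$ is an immersion at the identity. The same holds on $\Sn$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:adm}, $p$ is admissible. After shrinking $U$ we may assume that it is bounded. Suppose that \eqref{eq:locals} fails for $v_k$ with $C=k$, for every $\psi\in\M(K)$. Taking $\psi$ constant gives $\int_K|\nabla v_k|^p>k\int_Ue_{v_k}^p$. By Lemma \ref{lem:blow} and homogeneity, we may assume that $v_k\to\psi_0$ in $W^{1,p}_{\loc}(U)$, with $\psi_0\in\M(U)$ nonconstant. Then $w_k:=v_k\circ\psi_0^{-1}\to\id$ in $W^{1,p}_{\loc}(\psi_0(U))$.

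Cover $\psi_0(K)$ by finitely many balls with connected union, whose doubles are compactly contained in $\psi_0(U)$. On the $j$th ball, Proposition \ref{prop:pert} gives an approximation $\Psi_{j,k}\to\id$ of $w_k$ with error at most $CE(v_k;U)$. Applying \eqref{eq:patch} on the overlaps gives
\[
\|\Psi_{j,k}-\Psi_{1,k}\|_{C^1(\psi_0(K))}^s\leq C\,E(v_k;U).
\]
Hence $\int_{\psi_0(K)}N(|\nabla w_k-\nabla\Psi_{1,k}|)\leq CE(v_k;U)$. For $|B|\asymp1$ we have $(|A|+|B|)^{p-s}|A-B|^s\asymp N(|A-B|)$. So \eqref{eq:locals} holds for large $k$ with $\psi=\Psi_{1,k}\circ\psi_0$ and a constant independent of $k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
Take $p=n$. Suppose that $\deg u_k=1$ and $\int G(u_k,\phi)>k\,\Gamma_s(u_k)$ for all $\phi\in\M$. Then $\Gamma_s(u_k)\to0$ by \eqref{eq:trivial}. Normalize as in Lemma \ref{lem:cc}. The limit bubble carries the whole mass $\omega$, so $\Sigma$ is empty. After composing with the inverse of this bubble, $u_k\to\id$ in $W^{1,n}(\Sn)$.

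Fix $y\in\Sn$ and use $\pi_y$ as a chart on the domain. For a small fixed $r$ and large $k$, the rescaled Lemma \ref{lem:fold} applies to $u_k$ on $B_{4r}$. It gives $u_k^y\to\id$ in $W^{1,n}(B_{2r})$ and $E(u_k^y;B_{2r})\leq C\Gamma_s(u_k)$. Let $\Psi_k$ be given by Proposition \ref{prop:pert} on $B_r$, and put $\phi_{y,k}:=\pi_y^{-1}\circ\Psi_k\circ\pi_y$. Then $\phi_{y,k}\to\id$ in $\M$. Define
\[
g_k:=|\nabla u_k-\nabla\phi_{y,k}|+|u_k-\phi_{y,k}| .
\]
On $B_r\cap\{u_k\cdot y\geq0\}$, the chain rule gives $g_k\leq C(|\nabla u_k^y-\nabla\Psi_k|+|u_k^y-\Psi_k|)$, and the last term is bounded. On the rest of $B_r$ we have $N(g_k)\leq C(1+|\nabla u_k|^n)$, and Lemma \ref{lem:fold} applies. Hence $\int_{B_r}N(g_k)\leq C\Gamma_s(u_k)$.

Cover $\Sn$ by finitely many such coordinate balls and use \eqref{eq:patch} on the overlaps. We obtain $\phi_k\to\id$ in $\M$ with
\[
\int_{\Sn}G(u_k,\phi_k)\leq C\int_{\Sn}N\big(|\nabla u_k-\nabla\phi_k|+|u_k-\phi_k|\big)\leq C\,\Gamma_s(u_k).
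\]
This contradicts the choice of $u_k$.
\end{proof}

\section{Sharp Examples}\label{sec:sharp}

Let $T$ be the reflection in a hyperplane through the origin. Let $D_j=B(c_j,r_j)$, $1\leq j\leq d$, be balls with disjoint closures contained in $B_1$. Put $D_0:=\{|x|>1\}$ and $Y:=B_1\setminus\bigcup_{j\geq1}D_j$, and let $I_j$ be the inversion in $\partial D_j$. For $0<\eps\leq1$ define
\[
w:=\begin{cases}T\circ I_j&\text{on }D_j,\ 0\leq j\leq d,\\ T&\text{on }Y,\end{cases}\qquad u_{\eps,d}:=\sigma(\eps w).
\]
This is a Lipschitz map of $\Sn$. On each $D_j$ it agrees with an element of $\M$, and on $Y$ it is conformal and reverses orientation. The point $\sigma(\infty)$ has the preimages $c_1,\dots,c_d$, all positive, so the degree is $d$. Moreover
\begin{equation}\label{eq:ex}
\delta(u_{\eps,d})\asymp\Gamma_s(u_{\eps,d})\asymp\eps^n|Y|,
\end{equation}
with constants independent of $d$.

\begin{lemma}\label{lem:find}
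Let $B$ be a ball and let $h$ be positive and continuous on $\overline B$. Let $\{\phi_{i,k}\}_i$ be finite families of bubbles with $\max_i|\nabla\phi_{i,k}|\to h$ in $L^n(B)$. Then there are indices $i_k$ such that a subsequence of $\phi_{i_k,k}$ converges in $\M$.
\end{lemma}

\begin{proof}
For large $k$ there are $x_k\in\frac12B$ and $i_k$ with $|\nabla\phi_{i_k,k}(x_k)|\geq2c$, where $c>0$ is fixed. By \eqref{eq:bubble}, the parameters of this bubble satisfy $\lambda_k\geq c$ and $|x_k-z_k|^2\leq1/(c\lambda_k)$. If $\lambda_k\to\infty$ along a subsequence, its energy would concentrate at an interior point of $B$. This contradicts the equi-integrability of $\max_i|\nabla\phi_{i,k}|^n$. So the parameters stay in a compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We will use that $\|\max_i|\nabla\phi_i|-|\nabla u|\|_{L^n}^n\leq\D_s(u,\Phi)$.

(i) Fix the balls and let $u_\eps:=u_{\eps,d}$. The first assertion is \eqref{eq:ex}. Almost everywhere, $\nabla u_\eps/\eps\to f:=\nabla\sigma(0)\nabla w$. Suppose that $\|\nabla u_\eps-\sum_i\nabla\phi_{i,\eps}\|_{L^n}=o(\eps)$ along a sequence. Write $\eps^{-1}\sum_i\nabla\phi_{i,\eps}=P_\eps/Q_\eps$, where $P_\eps$ is a matrix polynomial and $Q_\eps$ is a scalar polynomial, both of degree at most $4d$. Normalize their coefficients and pass to a subsequence. We obtain polynomials $(P,Q)\neq(0,0)$ with $P=fQ$ almost everywhere, and in particular $Q\not\equiv0$. Since $f$ is constant on the interior of $Y$, it follows that $f$ is constant almost everywhere. This is false on $D_0$.

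Now let $d\geq2$ and $\D_s(u_\eps,\Phi_\eps)\to0$. For $j=1,2$, the maps $x\mapsto u_\eps(c_j+\eps x)$ converge smoothly on compact sets to a bubble. By Lemma \ref{lem:find}, every sequence $\eps\to0$ has a subsequence along which $\Phi_\eps$ contains bubbles with $\lambda\asymp1/\eps$ and $|z-c_j|\leq C\eps$, for $j=1,2$. Their interaction parameter is comparable to $\eps^2$.

(ii) By Vitali's covering theorem, choose balls $D_1,D_2,\dots$ as above that cover almost all of $B_1$. Put $u_d:=u_{1,d}$. By \eqref{eq:ex}, $\Gamma_s(u_d)\to0$ as $d\to\infty$. It suffices to rule out $\D_s(u_d,\Phi_d)\to0$ along a subsequence. Suppose that this happens.

For $j=1,2$ and $d\geq2$ we have $u_d=\psi_j:=\sigma\circ T\circ I_j$ on $D_j$. By Lemma \ref{lem:find} with $B=D_1$, some members $\phi_d$ of $\Phi_d$ subconverge to a bubble $\phi$. Moreover
\[
\int\min\{|\nabla\phi_d|,|\nabla\phi_d-\nabla u_d|\}^n\leq\D_s(u_d,\Phi_d)\to0 .
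\]
Since $\nabla\phi$ never vanishes, $\nabla\phi=\nabla\psi_j$ on $D_j$ for $j=1,2$. By analyticity, $\psi_1-\psi_2$ is constant. Both maps are onto $\Sn$, so $\psi_1=\psi_2$. Then $I_1=I_2$, which is false.

(iii) Let $1<p\leq n/2$, $U=B_2$, $K=\overline{B_1}$ and $v_\eps(x):=Tx/\max\{|x|,\eps\}^2$. Then $\int_Ue_{v_\eps}^p\asymp\eps^{n-2p}\leq1$. Suppose that \eqref{eq:local} holds with maps $\psi_\eps$. Their gradients are bounded in $L^p(B_{1/2}\setminus B_{1/4})$, and so they are bounded on $B_{1/2}$ by \eqref{eq:harnack}. Hence
\[
\int_{B_{1/2}\setminus B_\eps}\big(|x|^{-2}-C\big)_+^p\leq C\eps^{n-2p},
\]
which is false as $\eps\to0$.

Finally let $p>n/2$, $|\xi|=1$, $a_\pm:=\pm(1+\eps)\xi$ and $v_\eps(x):=\sum_\pm T(x-a_\pm)/|x-a_\pm|^2$. On $B_1$ we have $e_{v_\eps}\leq\min_\pm|x-a_\pm|^{-2}\leq1$. On the other hand, the $L^p$ norm of $\nabla v_\eps$ tends to infinity on both sets $B_1\cap B(\pm\xi,\frac12)$. Suppose that $\psi_\eps\in\M(B_1)$ and that $\nabla v_\eps-\nabla\psi_\eps$ is bounded in $L^p(B_1)$. Then $|\nabla\psi_\eps(0)|\leq C$ by \eqref{eq:harnack}. On whichever of the two sets is farther from the pole, $|\nabla\psi_\eps|\leq4|\nabla\psi_\eps(0)|$. This is a contradiction.
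\end{proof}

\appendix
\section{Auxiliary Results}\label{sec:app}

\subsection{Classical facts}
Let $n\geq3$. We use two classical theorems.

\emph{Liouville's theorem} (Gehring, Reshetnyak; see \cite[Chapter 5]{IM2}). If $U$ is connected, $v\in W^{1,n}_{\loc}(U;\R^n)$ and $\nabla v\in\Co$ almost everywhere, then $v\in\M(U)$.

\emph{The conformal Korn inequality} (Reshetnyak \cite{Res1}). Let $1<s<\infty$ and $w\in W^{1,s}(B_r;\R^n)$. There is a conformal Killing field $X$, that is, an element of the Lie algebra of the M\"obius group, with $X(0)=0$ and
\begin{equation}\label{eq:korn}
\|\nabla w-\nabla X\|_{L^s(B_r)}\leq C(n,s)\|S\nabla w\|_{L^s(B_r)} .
\end{equation}
Here $S$ is the symmetric trace-free part.

Let $B$ be a ball and $\psi\in\M(2B)$. Either $\nabla\psi$ is constant, or $\psi$ has a pole $a\notin2B$. In the second case $|\nabla\psi|=c|x-a|^{-2}$, and $|x-a|^4\nabla\psi$ is a polynomial of degree at most four. The function $|x-a|$ varies by a factor of at most $3$ on $B$, and all norms on these polynomials are equivalent. Hence there is $K_0=K_0(n)\geq1$ such that, for every constant matrix $A$ and every $m\geq1$,
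\begin{equation}\label{eq:harnack}
\sup_B|\nabla\psi|\leq9\inf_B|\nabla\psi|,\qquad\sup_B|\nabla\psi-A|\leq K_0\Big(\fint_{2B}|\nabla\psi-A|^m\Big)^{1/m}.
\end{equation}

\subsection{Compactness and large gradients}

\begin{defn}\label{def:adm}
An exponent $p>1$ is \emph{admissible} if the following holds for every connected open set $U$. If $v_k$ is bounded in $W^{1,p}_{\loc}(U;\R^n)$ and $e_{v_k}\to0$ in $L^p_{\loc}(U)$, then a subsequence converges in $W^{1,p}_{\loc}(U)$ to an element of $\M(U)$.
\end{defn}

\begin{lemma}\label{lem:CZ}
Let $m$ be admissible, $A\in\{0,I\}$ and $\lambda,\gamma>0$. There is $\eta=\eta(n,m,\gamma,\lambda)>0$, independent of $\lambda$ if $A=0$, with the following property. Let $v\in W^{1,m}(B_r;\R^n)$ and $g:=|\nabla v-A|$. If
\[
0<r'\leq r-10\Big(\frac1{\lambda^m|B_1|}\int_{B_r}g^m\Big)^{1/n},
\]
then
\[
\int_{B_{r'}\cap\{g>2K_0\lambda\}}g^m\leq\gamma\int_{B_r\cap\{g>\lambda/2\}}g^m+\frac{C(n)}{\eta^m}\int_{B_r\cap\{e_v>\eta\lambda/2\}}e_v^m .
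\]
\end{lemma}

\begin{proof}
We first choose $\eta$ so that, for every ball $B$,
\begin{equation}\label{eq:good}
\fint_{10B}g^m\leq\lambda^m\ \text{ and }\ \fint_{10B}e_v^m\leq(\eta\lambda)^m\quad\Longrightarrow\quad\int_{5B\cap\{g>2K_0\lambda\}}g^m\leq\frac\gamma2\lambda^m|B| .
\end{equation}
By scaling we may take $B=B_1$, and also $\lambda=1$ if $A=0$. Suppose that no $\eta$ works. After subtracting constants, a sequence of counterexamples $v_k$ converges in $W^{1,m}(5B)$ to some $\psi\in\M(10B)$ with $\fint_{10B}|\nabla\psi-A|^m\leq\lambda^m$. By \eqref{eq:harnack}, $|\nabla\psi-A|\leq K_0\lambda$ on $5B$. So $g_k\leq2|\nabla v_k-\nabla\psi|$ on $5B\cap\{g_k>2K_0\lambda\}$. The last integral in \eqref{eq:good} thus tends to zero, a contradiction.

Extend $g$ and $e_v$ by zero. For each Lebesgue point $x\in B_{r'}$ of $g^m$ with $g(x)>\lambda$, take the largest ball $B$ centred at $x$ with $\fint_Bg^m=\lambda^m$. Its radius is at most $(r-r')/10$, so $10B\subset B_r$. By maximality, the averages of $g^m$ over $5B$ and $10B$ are at most $\lambda^m$. Choose a disjoint subfamily $\{B^j\}$ such that the balls $5B^j$ cover all these points. Since $m>1$,
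\[
\lambda^m|B^j|\leq2\int_{B^j\cap\{g>\lambda/2\}}g^m .
\]
By \eqref{eq:good}, the balls with $\fint_{10B^j}e_v^m\leq(\eta\lambda)^m$ contribute at most the first term in the lemma.

Each remaining ball contributes at most $5^n\lambda^m|B^j|$. These balls are disjoint and lie in the set where the uncentred maximal function of $e_v^m$ exceeds $(\eta\lambda)^m$. By the weak type inequality, this set has measure at most $C(n)(\eta\lambda)^{-m}\int_{\{e_v>\eta\lambda/2\}}e_v^m$. This gives the second term.
\end{proof}

\begin{lemma}\label{lem:adm}
Every $p\geq n$ is admissible. If $n$ is even, every $p>n/2$ is admissible.
\end{lemma}

\begin{proof}
Let $v_k$ be as in Definition \ref{def:adm}. We may assume that $v_k\rightharpoonup v$ in $W^{1,p}_{\loc}(U)$.

\emph{Step 1: $p=n$.} By \eqref{eq:F}, $|\nabla v_k|^n-\det\nabla v_k\to0$ in $L^1_{\loc}$. Jacobians converge in the sense of distributions. So for $0\leq\zeta\in C_c^\infty(U)$,
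\[
\lim_k\int\zeta|\nabla v_k|^n=\int\zeta\det\nabla v\leq\int\zeta|\nabla v|^n .
\]
By weak lower semicontinuity, equality holds. Hence the convergence is strong and $\nabla v\in\Co$. Liouville's theorem gives $v\in\M(U)$.

\emph{Step 2: $n=2l$ and $p>l$.} We use the linear structure discovered in \cite{IM1}, as in \cite{MSY}. Let $A^\sharp$ denote the pull-back by a matrix $A$ on constant $l$-forms. If $A\in\Co$, then $A^\sharp$ commutes with the Hodge star, and its operator norm is $|A|^l$. By homogeneity,
\begin{equation}\label{eq:minors}
\|A^\sharp*-*A^\sharp\|\leq C|A|^{l-1}e(A),\qquad|A|^l\leq C\big(\|A^\sharp\|+e(A)^l\big).
\end{equation}

Fix a constant $l$-form $\xi$ and put $\alpha_k:=(\nabla v_k)^\sharp\xi$. The forms $\alpha_k$ and $(\nabla v_k)^\sharp(*\xi)$ are closed. By \eqref{eq:minors}, $d*\alpha_k=d\beta_k$ with $\beta_k\to0$ in $L^{p/l}_{\loc}$. Since $p/l>1$, the Calder\'on--Zygmund inequality applies. On each ball compactly contained in $U$, it shows that $\alpha_k$ is a harmonic form plus a form tending to zero in $L^{p/l}$. Minors are weakly continuous, so $(\nabla v_k)^\sharp\to(\nabla v)^\sharp$ strongly in $L^{p/l}_{\loc}$. The limit is harmonic, and hence locally bounded. By \eqref{eq:minors}, the functions $|\nabla v_k|^p$ are locally equi-integrable.

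Pass to a subsequence along which the minors and the residuals converge almost everywhere. For almost every $x$, the sequence $\nabla v_k(x)$ is bounded. Each of its cluster points $B$ lies in $\Co$ and satisfies $B^\sharp=\nabla v(x)^\sharp$. If $B\neq0$, all products of $l$ distinct singular values of $\nabla v(x)$ equal $|B|^l$. Since $l<n$, all these singular values equal $|B|$. Thus $\limsup_k|\nabla v_k|\leq|\nabla v|$ almost everywhere.

Equi-integrability and uniform convexity now give strong convergence in $W^{1,p}_{\loc}$. Hence $\nabla v\in\Co$, and $|\nabla v|^l=\|(\nabla v)^\sharp\|$ is locally bounded. Liouville's theorem applies.

\emph{Step 3: $p>n$.} By Step 1, $v\in\M(U)$ and $v_k\to v$ in $W^{1,n}_{\loc}$. Fix concentric balls $B'\Subset B\Subset U$. There is $\lambda_0$ such that Lemma \ref{lem:CZ}, with $m=n$ and $A=0$, applies to this pair of balls for all $k$ and all $\lambda\geq\lambda_0$. Multiply its conclusion by $\lambda^{p-n-1}$ and integrate over $\lambda>\lambda_0$. This gives
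\[
\int_{B'\cap\{|\nabla v_k|>4K_0\lambda_0\}}|\nabla v_k|^p\leq C\gamma\int_B|\nabla v_k|^p+C_\gamma\int_Be_{v_k}^p ,
\]
with $C$ and $\lambda_0$ independent of $\gamma$. Letting $k\to\infty$ and then $\gamma\to0$, we see that the left-hand side tends to zero. Together with convergence in measure, this gives $\nabla v_k\to\nabla v$ in $L^p(B')$.
\end{proof}

\end{document}
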